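\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\begin{document}
\title{\textbf{Logarithmic K-stability and weighted complete intersections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that every quasi-smooth Fano weighted complete intersection of codimension $c$, whose equations vanish to order three at the origin, is K-stable if it satisfies the Lichnerowicz bound with a factor $c+1$ to spare.
\end{abstract}

\section{Introduction}

A Fano orbifold with finite automorphism group has a K\"ahler-Einstein metric exactly when it is K-stable. The logarithmic version of this statement, formulated in \cite{Li}, is also a theorem for log Fano pairs \cite{LXZ}. It remains difficult to decide whether a given variety is stable. The standard test case is the following.

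\begin{conj}[see \cite{CDD}]\label{conj}
A smooth Fano complete intersection in projective space, other than a linear space or a quadric, is K-stable.
\end{conj}

This is known for general complete intersections \cite{CDD}. Results about every smooth member include hypersurfaces of index two \cite{AZ22}, hypersurfaces whose dimension is at least the cube of the index \cite{AZ23}, and complete intersections of index one and small codimension \cite{Zh}. For quartics see \cite{LX}.

The question is also important for arbitrary weights, where it produces Sasaki-Einstein manifolds \cite{BGK}. Let $P=\C[x_1,\dots,x_N]$ be graded by positive integers $\deg x_i=a_i$ without common factor, with $a_1\le\dots\le a_N$. Let $F_1,\dots,F_c$, $c\ge1$, be homogeneous of degrees $d_1,\dots,d_c$ and without linear terms. Assume that their Jacobian matrix has rank $c$ at every point of
\[
C=\{F_1=\dots=F_c=0\}\subset\C^N
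\]
other than the origin, that $\dim C=n+1\ge2$, and that the index
\[
I=\sum_i a_i-\sum_j d_j
\]
is positive. The quotient of $C\setminus\{0\}$ by $\C^*$ is a Fano orbifold $(X,\Delta)$ of dimension $n$, where $\Delta$ is the branch divisor. There is now an obstruction, called the Lichnerowicz bound.

\begin{prop}[\cite{GMSY}]
If $(X,\Delta)$ is K\"ahler-Einstein, then $I\le (n+1)a_1$.
\end{prop}

For Brieskorn-Pham equations the strict inequality is sufficient \cite{LST}. For arbitrary equations there are results for hypersurfaces of small index \cite{ST,CFST} and for threefolds of index one \cite{WCI}. We prove a converse for arbitrary dimension, codimension and weights, with no generality assumption on the equations.

\begin{thm}\label{main}
Assume that no $F_j$ contains a monomial $x_ix_k$, and that
\[
I\le\frac{(n+1)a_1}{c+1}.
\]
Then $(X,\Delta)$ is K-stable. It has an orbifold K\"ahler-Einstein metric, and the link of $C$ has a Sasaki-Einstein metric.
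\end{thm}

This follows from an estimate for the stability threshold $\delta(X,\Delta)$. For a Fano manifold, $\min\{1,\delta\}$ is the greatest Ricci lower bound $R(X)$ studied in \cite{Li}; see \cite{BBJ}. Put
\[
\theta=\max\Big\{\sum_{i=1}^{c+1}\frac1{a_i}-\sum_{j=1}^c\frac1{d_j},\ \ \frac2{a_1}-\frac1{a_N}\Big\},
\qquad\text{so that}\quad \frac1{a_1}\le\theta<\frac{c+1}{a_1}.
\]

\begin{thm}\label{delta}
Assume that $a_i=a_k$ whenever a monomial $x_ix_k$ occurs in some $F_j$. Then
\[
\delta(X,\Delta)\ge\min\Big\{1,\frac{n+1}{I\theta}\Big\}.
\]
If no monomial $x_ix_k$ occurs and $I\theta<n+1$, then $\delta(X,\Delta)>1$.
\end{thm}

We also obtain the exact range of stable cone angles, a question considered in \cite{LS}.

\begin{cor}\label{cor}
Let $n\ge2$, and let $Y=\{F_0=0\}\subset X$ be a quasi-smooth divisor of degree $d_0$. Assume that $F_0,\dots,F_c$ vanish to order three at the origin and that $d_0<I\le na_1/(c+2)$. For rational $\beta\in(0,1]$, the pair $(X,\Delta+(1-\beta)Y)$ is log-K-stable if and only if $\beta>(I-d_0)/(nd_0)$.
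\end{cor}

These results fall short of Conjecture \ref{conj}. For equations of one degree $d\ge3$ in ordinary projective space, they prove it when $I<d$. The factor $c+1$ in Theorem \ref{main} is optimal for $c=1$, but we do not expect this for larger $c$.

The proof starts from the optimal degeneration of \cite{BLZ,LXZ}. We extend it to a degeneration of $\C^N$, giving the equations the smallest possible order of vanishing. The new ambient space satisfies a logarithmic stability inequality, with cone angles along the limits of the equations. The vector fields $\partial/\partial x_i$ specialize to locally nilpotent vector fields on it. From these we construct valuations which violate the inequality.

\section{Log-Futaki invariant of a valuation}

By a \emph{cone} we mean $\Spec B$, where $B=\bigoplus_{\ell\ge0}B_\ell$ is a finitely generated normal Gorenstein domain of dimension $M\ge2$, with $B_0=\C$, whose degrees have no common factor. Let $\Omega$ be a homogeneous generator of its canonical module. Since $\dim B_\ell$ is asymptotic to a constant times $\ell^{M-1}$, we have
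\begin{equation}\label{sum}
\sum_{k\ge1}\dim B_{\ell-ak}\sim\frac{\ell\dim B_\ell}{aM}.
\end{equation}

A \emph{valuation} will mean $\eta=q\cdot\ord_E$, where $q\ge0$ is rational and $E$ is a prime divisor on a normal variety birational to $\Spec B$. We always require $\eta$ to be $\C^*$-invariant, and we allow it to take negative values on $B$. Let $W_\ell(\eta)$ be the maximum of $\sum_i\eta(g_i)$ over bases $\{g_i\}$ of $B_\ell$. It is attained by the bases compatible with the filtration defined by $\eta$. Set
\[
A(\eta)=q(1+\ord_E\Omega),\qquad
S(\eta)=\lim_{\ell\to\infty}\frac{W_\ell(\eta)}{\ell\dim B_\ell},\qquad
h(\eta)=\min_g\frac{\eta(g)}{\deg g}.
\]
Here $g$ runs over the homogeneous elements of positive degree, or equivalently over a set of homogeneous generators.

Let $\xi$ be a grading of $B$ commuting with the given one, and suppose that $\eta$ is invariant under it. Adding $t\xi$ to the values of $\eta$ on homogeneous elements gives a valuation $\eta+t\xi$. Then
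\begin{equation}\label{shift}
A(\eta+t\xi)=A(\eta)+tA(\xi),\qquad S(\eta+t\xi)=S(\eta)+tS(\xi),
\end{equation}
where $A(\xi)$ is the $\xi$-degree of $\Omega$. In particular this applies to $\xi=\deg$, and $\eta+t\deg$ is centered at the vertex for $t\gg0$.

Suppose that the cone is klt and that $\Omega$ has degree $I$. Its quotient is a log Fano pair, and the nontrivial valuations with $h=0$ correspond to the divisorial valuations on the quotient (see \cite{LWX} for this dictionary). The stability threshold \cite{BJ} is given by
\[
I\delta=\inf_{h(\eta)=0}\frac{A(\eta)}{S(\eta)}.
\]
The pair is K-semistable if and only if $\delta\ge1$, and K-stable if and only if $\delta>1$ \cite{BJ,LXZ}. Put $\rho=I\delta/M$ and $\varepsilon=I-\rho M$. By \eqref{shift},
\begin{equation}\label{ss}
A(\eta)-\rho MS(\eta)\ge\varepsilon h(\eta)\qquad\text{for all }\eta.
\end{equation}

We will use the following uniform estimate. For every $\gamma>0$ there is a constant $K$ such that, for all $\ell$ and all $\eta$ with $h(\eta)=0$,
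\begin{equation}\label{unif}
W_\ell(\eta)\le\big((1+\gamma)\ell\dim B_\ell+K\big)S(\eta).
\end{equation}
For large and divisible $\ell$ this is \cite[Corollary 3.6]{BJ}. It follows for the other $\ell$, because $\eta\ge0$ on $B$ and multiplication by an element of bounded degree embeds $B_\ell$ in such a graded piece.

\begin{defn}
Let $f_1,\dots,f_c\in B$ be homogeneous of degrees $d_j\ge\rho$. The log-Futaki invariant of $\eta$, for the cone angles $2\pi\rho/d_j$ along $\{f_j=0\}$, is
\[
\Fut(\eta)=A(\eta)-\sum_{j=1}^c\Big(1-\frac{\rho}{d_j}\Big)\eta(f_j)-\rho MS(\eta).
\]
\end{defn}

When $\Fut(\deg)=0$, this is the valuative form, due to Fujita and Li, of the invariant in \cite{Li}, up to a negative factor.

We now estimate $A$ and $S$ for two kinds of valuations built from vector fields. For a locally nilpotent derivation $D$ of a domain, let $\deg_Dg$ be the largest $k$ with $D^kg\ne0$. This is additive on products. We often use that two filtrations of a finite dimensional vector space have a common compatible basis.

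\begin{lem}\label{degree}
Let $D\ne0$ be a homogeneous locally nilpotent derivation of $B[1/\Phi]$, where $\Phi\in B$ is homogeneous and $D\Phi=0$. Then $\eta=-\deg_D$ is a valuation with $A(\eta)=-1$. If $D$ preserves $B$ and has degree $-a<0$, then $MS(\eta)\ge-1/a$.
\end{lem}

\begin{proof}
By the local slice construction \cite{Fr}, an open subset of $\Spec B$ has the form $U\times\C_z$, with $U$ smooth and $D=\partial/\partial z$. Then $\eta$ is the order along $z=\infty$. The form $\Omega$ has no zeros or poles on $U\times\C$, so it equals $\Omega_U\wedge dz$, and $A(\eta)=-1$. Finally,
\[
-W_\ell(\eta)=\sum_{k\ge1}\mathrm{rank}(D^k|B_\ell)\le\sum_{k\ge1}\dim B_{\ell-ak}
\]
under the last assumption, and we apply \eqref{sum}.
\end{proof}

\begin{lem}\label{flow}
Let $D\neq0$ be a homogeneous derivation of $B$ of degree $-a<0$. Let $x\ne0$ be homogeneous of positive degree with $Dx=0$, let $\Gamma$ be a component of $\{x=0\}$, and put $\nu=\ord_\Gamma$. Let $e\ge0$ be the order of the vector field $D$ along $\Gamma$. For an integer $b>e$, the formula
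\[
\eta(g)=\min_{k\ge0}\big(\nu(D^kg)-bk\big)
\]
defines a valuation with the following properties.
\begin{enumerate}
\item $A(\eta)=1-(b-e)$.
\item $MS(\eta)\ge 1/\deg x-(b-e)/a$.
\item If $e\ge1$ and $b=e+1$, then $S(\eta)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since it lowers the degree, $D$ is locally nilpotent. Let $\pi$ be a local equation of $\Gamma$. The vector field $\pi^{-e}D$ kills $x$, so it is tangent to $\Gamma$, and it does not vanish on $\Gamma$. Hence
\begin{equation}\label{raise}
\nu(Dg)\ge\nu(g)+e\quad\text{for all }g,\text{ with equality for some }g.
\end{equation}

(1) Extend $\nu$ to $B[t]$ by $\tilde\nu(\sum g_kt^k)=\min(\nu(g_k)-bk)$. Its log discrepancy with respect to $\Omega\wedge dt$ is $1-b$. Let $p:\Spec B\times\C\to\Spec B$ be the flow of $D$. Then $\eta=\tilde\nu\circ p^*$ is the restriction of a divisorial valuation to a subfield. It is nontrivial because $\eta(x)>0$, so it is divisorial. The flow preserves $\Omega$, so $\Omega\wedge dt=p^*\Omega\wedge dt$.

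In characteristic zero, $p$ is log smooth at the generic points of the two divisors. Thus a generator of the logarithmic top forms upstairs is the product of one from downstairs and a generator of the relative logarithmic differentials. The vector field $\partial_t-D$ is tangent to the fibres of $p$, and $dt$ takes the value $1$ on it. By \eqref{raise} and $b>e$, its order as a logarithmic vector field is $e$. So $dt$ has order $-e$ as a relative logarithmic differential, and $1-b=A(\eta)-e$.

(2) Observe that
\[
\eta(D^jg)=bj+\min_{k\ge j}\big(\nu(D^kg)-bk\big).
\]
So $D$ induces a derivation $\bar D$ of the domain $\bar B=\gr_\eta B$, which raises $\eta$ by $b$. If $\bar g$ is the initial form of $g$, then $\deg_{\bar D}\bar g$ is the largest $k$ attaining the minimum in the definition of $\eta(g)$. By \eqref{raise},
\begin{equation}\label{lower}
\eta(g)\ge\nu(g)-(b-e)\deg_{\bar D}\bar g.
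\end{equation}
Put $r_k(\ell)=\mathrm{rank}(\bar D^k|\bar B_\ell)$. Refine the $\eta$-filtration of $B_\ell$ by the kernels of the $\bar D^k$, and sum \eqref{lower} over a basis compatible with this filtration and with $\nu$. We get
\[
W_\ell(\eta)\ge W_\ell(\nu)-(b-e)\sum_{k\ge1}r_k(\ell).
\]
Now $r_k(\ell)\le\dim B_{\ell-ak}$ and $W_\ell(\nu)\ge\sum_{k\ge1}\dim B_{\ell-k\deg x}$, so \eqref{sum} gives (2).

(3) Suppose that $\bar g=\bar D^j\bar g'\ne0$, with $\bar g'$ homogeneous for $\eta$. Applying \eqref{lower} to $\bar g'$ gives
\[
\eta(\bar g)\ge bj-(j+\deg_{\bar D}\bar g)\ge j-\deg_{\bar D}\bar g.
\]
Sum this over an $\eta$-homogeneous basis of $\bar B_\ell$ compatible with the kernels and with the images of the powers of $\bar D$. For $\ell\le L$ we find
\[
W_\ell(\eta)\ge\sum_{k=1}^L\big(r_k(\ell+ak)-r_k(\ell)\big),
\]
and therefore
\begin{equation}\label{tele}
\sum_{\ell\le L}W_\ell(\eta)\ge\sum_{k=1}^L\ \sum_{\ell=L+1}^{L+ak}r_k(\ell).
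\end{equation}
Equality in \eqref{raise} holds for some homogeneous $z\in B$, and then $\bar D\bar z\ne0$ because $b>e$. So $\bar D^k$ is injective on $\bar z^k\bar B$, and $r_k(\ell)\ge\dim B_{\ell-k\deg z}$. The terms with $k\le L/(2\deg z)$ make the right side of \eqref{tele} at least a positive constant times $L^{M+1}$. Hence $S(\eta)>0$.
\end{proof}

\section{Log-K-stability of a total space}

Let $V=\Spec B$ be a cone of dimension $N=m+c$. Let $f_1,\dots,f_c$ be a homogeneous regular sequence of degrees $d_j$, such that $C_0=\Spec R_0$, with $R_0=B/(f)$, is a klt cone of dimension $m$. We show that stability passes from $C_0$ to $V$ with suitable cone angles. For one smooth divisor the angle appears in \cite{LS}. The method of proof is that of \cite{AZ22}.

Fix $\ell$. Filter $B$ by the order in $f_1,\dots,f_c$, counted with positive integer weights which separate all monomials $f^\alpha$ of degree at most $\ell$. The associated graded ring is $R_0[f]$. For a basis of $B_\ell$ compatible with this \emph{$f$-filtration}, the initial forms are $f^\alpha g_{\alpha,i}$, where $\{g_{\alpha,i}\}_i$ is a basis of $(R_0)_{\ell-\alpha\cdot d}$ for each $\alpha$. Write the product of all these initial forms as $f_1^{e_1}\cdots f_c^{e_c}G$, with $G\in R_0$, and put $T=\ell\dim B_\ell$. By \eqref{sum}, as $\ell\to\infty$,
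\begin{equation}\label{count}
\frac{e_j}T\longrightarrow\frac1{Nd_j},\qquad \frac{\deg G}T\longrightarrow\frac mN.
\end{equation}

\begin{prop}\label{total}
Let $I$ be the degree of the volume form of $C_0$. Suppose that $C_0$ satisfies \eqref{ss}, where $0<\rho\le\min_jd_j$ and $\varepsilon=I-\rho m\ge0$. Then $\Fut(\eta)\ge\varepsilon h(\eta)$ for every valuation $\eta$ on $V$.
\end{prop}

\begin{proof}
The volume form of $V$ has degree $I+\sum d_j$, so $\Fut(\deg)=\varepsilon$. By \eqref{shift} we may assume that $\eta$ is centered at the vertex. Fix $0<\mu<\rho N$ and take $\ell$ large. Choose a basis $\{g_i\}$ of $B_\ell$ compatible with $\eta$ and with the $f$-filtration. Let $\mathfrak a$ be the ideal generated by $B_q$, where $q$ is divisible by the degrees of a set of generators of $B$. We claim that
\begin{equation}\label{pair}
\Big(V,\ \sum_j\big(1-\tfrac\rho{d_j}\big)\mathrm{div}f_j+\frac\mu T\sum_i\mathrm{div}g_i,\ \mathfrak a^{\varepsilon/q}\Big)
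\end{equation}
is log canonical at the vertex.

The $f$-filtration degenerates $V$ to $C_0\times\C^c$. By inversion of adjunction \cite{Ka}, it suffices to show that the product of the pairs
\[
\Big(C_0,\ \frac\mu T\mathrm{div}G,\ (\mathfrak aR_0)^{\varepsilon/q}\Big),\qquad
\Big(\C^c,\ \sum_j\big(1-\tfrac\rho{d_j}+\tfrac{\mu e_j}T\big)\{f_j=0\}\Big)
\]
is log canonical. The coefficients of the second pair are less than $1$ by \eqref{count}. The first can be tested on invariant valuations $\zeta+t\deg$, with $h(\zeta)=0$ and $t\ge0$. There are $O(\ell^c)=o(T)$ exponents $\alpha$, so \eqref{unif} and \eqref{count} give
\[
\frac\mu T\zeta(G)\le\rho mS(\zeta)\le A(\zeta),\qquad \frac\mu T\deg G+\varepsilon\le I
\]
for large $\ell$, uniformly in $\zeta$. This proves the claim. Evaluate \eqref{pair} on $\eta$, and let $\ell\to\infty$ and then $\mu\to\rho N$.
\end{proof}

\section{Optimal degeneration and its ambient space}

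We return to $C=\Spec R$, where $R=P/(F)$, and put $m=n+1$. Assume that $\delta=\delta(X,\Delta)\le1$, and set
\[
\rho=\frac{I\delta}m,\qquad\varepsilon=I(1-\delta)\ge0.
\]
Until the proof of Theorem \ref{delta} we also assume
\begin{equation}\label{small}
\rho\theta<1.
\end{equation}
In particular $\rho<a_1<d_j$.

\begin{thm}[\cite{BLZ}, \cite{LXZ}]
If a log Fano pair has $\delta\le1$, then $\delta$ is computed by a divisorial valuation. This valuation induces a special test configuration, whose central fibre is a log Fano pair with the same $\delta$.
\end{thm}

In terms of cones, we get a nontrivial valuation $v$ on $R$ with $h(v)=0$ and $A(v)=\rho mS(v)$, which we scale to be integer valued. The ring $R_0=\gr_vR$ defines a klt cone $C_0$ satisfying \eqref{ss}. Besides the degree, $R_0$ has a nonnegative grading $\xi$ by the values of $v$, which we call the \emph{level}. The volume form of $C$ specializes to a volume form of $C_0$, of degree $I$ and level $A(v)$.

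Fix homogeneous elements $\bar y_i\in R$ whose initial forms generate $R_0$, and put $w_i=v(\bar y_i)$. Introduce variables $U_i$ of level $w_i$. Fix a set $\mathcal B$ of exponents $\beta$ such that the $U^\beta$ give a basis of $R_0$. Fix also finitely many relations $r_k(U)$ among the $\bar y_i$, homogeneous for the degree, whose parts of lowest level generate the kernel of $\C[U]\to R_0$. Let $l_k$ be the lowest level in $r_k$.

For any homogeneous lifts $y_i\in P$ of the $\bar y_i$, the products $F^\alpha y^\beta$, $\beta\in\mathcal B$, form a basis of $P$. Since $r_k(y)$ lies in the ideal $(F)$, we have
\begin{equation}\label{exp}
r_k(y)=\sum_{\alpha\ne0,\ \beta\in\mathcal B}c_{k\alpha\beta}F^\alpha y^\beta.
\end{equation}

\begin{defn}
A rational number $u>0$ is admissible if, for some choice of the lifts, every nonzero term in \eqref{exp} satisfies $u|\alpha|+w\cdot\beta\ge l_k$.
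\end{defn}

All large $u$ are admissible. For admissible $u$, give $y_i$ level $w_i$ and $F_j$ level $u$. Let $v_u(g)$ be the largest $l$ such that $g\in P$ is a combination of monomials in $y$ and $F$ of level at least $l$. Let $B$ be the associated graded ring and $f_j\in B$ the class of $F_j$.

By \eqref{exp}, $B/(f)$ is a quotient of $R_0$. So the $f^\alpha y^\beta$ span $B$, and they form a basis because $\dim B_\ell=\dim P_\ell$. Thus $f$ is a regular sequence and $B/(f)=R_0$. It follows that $B$ is a normal Gorenstein domain, so $V=\Spec B$ is a cone and $v_u$ is multiplicative. Let $B^0\neq\C$ be the part of level zero. It is also the part of level zero of $R_0$. For a valuation $\eta$, let $h^0(\eta)$ be the minimum of $\eta(g)/\deg g$ over homogeneous $g\in B^0$ of positive degree.

\begin{prop}\label{tw}
For valuations $\eta$ invariant under both gradings,
\begin{align}
A(\eta)-\rho mS(\eta)&\ge\varepsilon h^0(\eta)\quad\text{on }C_0,\label{twC}\\
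\Fut(\eta)&\ge\varepsilon h^0(\eta)\quad\text{on }V.\label{twV}
\end{align}
\end{prop}

\begin{proof}
On $C_0$ we have $A(\xi)=A(v)$ and $S(\xi)=S(v)$. On $V$, adjunction and \eqref{count} give
\[
A(\xi)=A(v)+cu,\qquad NS(\xi)=mS(v)+\sum_j\frac u{d_j}.
\]
So both left sides vanish on $\xi$, and they do not change when $\eta$ is replaced by $\eta+t\xi$. Computing on generators, we see that $h(\eta+t\xi)=h^0(\eta)$ for $t\gg0$. Now apply \eqref{ss} and Proposition \ref{total}.
\end{proof}

\section{Weighted complete intersections}

\subsection{Vector fields of lowest level}

The ring $B^0$ is the quotient of $P$ by the prime ideal $\{v_u>0\}$, which contains the $F_j$. So $\Spec B^0$ is a subcone of $C$ of positive dimension. Let $\varphi_{ij}\in B^0$ be the image of $\partial F_j/\partial x_i$. Quasi-smoothness gives
\begin{equation}\label{rank}
(\varphi_{ij})\text{ has rank $c$ at every point of }\Spec B^0\setminus\{0\}.
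\end{equation}

Let $\tau$ be the smallest number such that $v_u(\partial g/\partial x_i)\ge v_u(g)-\tau$ for all $i$ and $g$. It exists, since by the Leibniz rule it is enough to test the generators $y$ and $F$. The $\partial/\partial x_i$ induce commuting derivations $D_i$ of $B$, of degree $-a_i$ and level $-\tau$, which are not all zero. By \eqref{rank} we have $\tau\ge u>0$. Hence the $D_i$ kill $B^0$.

\begin{lem}\label{tau}
We have $\tau=u$, so that $D_if_j=\varphi_{ij}$. There is a smallest admissible $u$.
\end{lem}

\begin{proof}
Suppose that $\tau>u$. Then $D_if_j$ has negative level and is zero. Take $D_i\ne0$, and take $k$ maximal with $D_i(B)\subset(f)^k$. The components of the induced map
\[
R_0\longrightarrow(f)^k/(f)^{k+1}=\bigoplus_{|\alpha|=k}R_0f^\alpha
\]
are derivations of $R_0$. One of them, say $D$, is nonzero. It has negative level and degree at most $-a_1$. Lemma \ref{degree} and \eqref{twC}, applied to $-\deg_D$, give $-1+\rho/a_1\ge0$. This contradicts \eqref{small}.

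Some $w_i$ is positive, and some derivative of $y_i$ of order at most $\deg y_i$ is a nonzero constant. So every admissible $u$ satisfies $u=\tau\ge w_i/\deg y_i$. Only finitely many pairs $(\alpha,\beta)$ can occur in \eqref{exp}, whatever the lifts. Hence the infimum of the admissible numbers is attained.
\end{proof}

From now on $u$ is the smallest admissible number. Choose rows $i_1,\dots,i_c$ of $(\varphi_{ij})$ with nonzero determinant $\Phi$. Cramer's rule gives unique $B^0[1/\Phi]$-linear combinations $\sigma_1,\dots,\sigma_c$ of $D_{i_1},\dots,D_{i_c}$ with $\sigma_jf_k=\delta_{jk}$. These are commuting locally nilpotent derivations of $B[1/\Phi]$, and $\sigma_j$ has degree $-d_j$ and level $-u$. By the slice theorem \cite{Fr},
\begin{equation}\label{slice}
B[1/\Phi]=B'[f_1,\dots,f_c],\qquad\sigma_j=\partial/\partial f_j,
\end{equation}
where the common kernel $B'$ maps isomorphically onto $R_0[1/\Phi]$.

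\begin{lem}\label{span}
For every $i$ we have $D_i=\sum_j\varphi_{ij}\sigma_j$.
\end{lem}

\begin{proof}
Suppose that $D=D_{i_0}-\sum_j\varphi_{i_0j}\sigma_j$ is nonzero. Then $i_0$ differs from $i_1,\dots,i_c$. The derivation $D$ is locally nilpotent, kills the $f_j$ and commutes with the $\sigma_j$. So it restricts to a nonzero derivation of $B'\cong R_0[1/\Phi]$. Let $\eta=-\deg_D$ on $R_0$. We estimate $S(\eta)$.

For $g\in B$, let $\kappa(g)$ be the largest order of a monomial in $D_{i_0},\dots,D_{i_c}$ which does not kill $g$. For a basis of $B_\ell$ compatible with $\kappa$, the sum of the values of $\kappa$ is the sum, over $k\ge1$, of the ranks of the maps
\[
g\longmapsto\big(D_{i_0}^{\gamma_0}\cdots D_{i_c}^{\gamma_c}g\big)_{|\gamma|=k}.
\]
Each of these is the associated graded map of the corresponding map on $P_\ell$, given by partial derivatives. Passing to the associated graded map does not increase the rank. So the sum is at most the total exponent of $x_{i_0},\dots,x_{i_c}$ in all monomials of $P_\ell$. By \eqref{sum},
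\begin{equation}\label{up}
\sum_g\kappa(g)\le\frac{\ell\dim B_\ell}N\Big(\sum_{i=1}^{c+1}\frac1{a_i}+o(1)\Big).
\end{equation}

We can also compute $\kappa$ using $D,\sigma_1,\dots,\sigma_c$, since the two systems differ by an invertible matrix over $B^0[1/\Phi]$. If $g$ has initial form $f^\alpha g_\alpha$ for the $f$-filtration, then \eqref{slice} shows that $\kappa(g)\ge|\alpha|+\deg_Dg_\alpha$. Choose the basis compatible with the $f$-filtration as well. By \eqref{count},
\begin{equation}\label{down}
\sum_g\kappa(g)\ge\frac{\ell\dim B_\ell}N\Big(\sum_{j=1}^c\frac1{d_j}-mS(\eta)+o(1)\Big).
\end{equation}
Comparing \eqref{up} and \eqref{down}, we get $-mS(\eta)\le\theta$. We also have $A(\eta)=-1$ and $h^0(\eta)=0$. So \eqref{twC} gives $\rho\theta\ge1$, against \eqref{small}.
\end{proof}

\begin{lem}\label{pole}
Some $\sigma_j$ is not regular on $V$.
\end{lem}

\begin{proof}
Otherwise the slice theorem gives $B=B''[f]$, where $B''$ is a bigraded subring mapping isomorphically onto $R_0$. The element of $B''$ corresponding to the initial form of $\bar y_i$ is $y_i$ plus a combination of terms $f^\alpha y^\beta$, with $\alpha\ne0$, of the same degree and level. The same expression with $F$ in place of $f$ defines a new lift $y_i'\in P$ of $\bar y_i$.

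The basis $F^\alpha y'^\beta$ is again compatible with $v_u$. The initial forms of the $y_i'$ satisfy the relations of $R_0$, so $v_u(r_k(y'))>l_k$. For the new lifts, all the inequalities in the definition of admissibility are therefore strict. A slightly smaller $u$ is then admissible, which is a contradiction.
\end{proof}

\begin{prop}\label{field}
There are a prime divisor $\Gamma\subset V$, invariant under both gradings, an index $i$, and a nonzero derivation $D$ of $B$ of degree $-a_i$ and level $-u$, with the following properties.
\begin{enumerate}
\item Every homogeneous element of $B^0$ of positive degree vanishes on $\Gamma$.
\item Each $Df_j$ equals $\varphi_{ij}$ or $0$.
\item If $e$ is the order of $D$ along $\Gamma$, then $\ord_\Gamma(Df_j)\ge e+1$ for all $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $J$ be the set of $j$ for which $\sigma_j$ is not regular. It is nonempty by Lemma \ref{pole}. Choose $j_0\in J$ with $d_{j_0}$ minimal. As $V$ is normal, $\sigma_{j_0}$ has a pole along a prime divisor $\Gamma$. This divisor is invariant because $\sigma_{j_0}$ is bihomogeneous. By Lemma \ref{span}, the $\sigma_j$ are regular wherever some maximal minor of $(\varphi_{ij})$ is nonzero. So \eqref{rank} gives (1). Put $\nu=\ord_\Gamma$ and $h=h^0(\nu)>0$.

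The derivations
\[
D_i'=D_i-\sum_{j\notin J}\varphi_{ij}\sigma_j=\sum_{j\in J}\varphi_{ij}\sigma_j
\]
are regular. By \eqref{rank}, the maximal minors of $(\varphi_{ij})_{j\in J}$ generate an ideal of $B^0$ containing a power of every homogeneous element of positive degree. Applying this to an element which computes $h$, we find such a minor $\Psi$ with $\nu(\Psi)=h\deg\Psi$. Cramer's rule for this minor gives
\[
\sigma_{j_0}=\sum_i\psi_iD_i',\qquad \deg\psi_i=a_i-d_{j_0},\qquad\nu(\psi_i)\ge h(a_i-d_{j_0}).
\]
One of the terms has a pole along $\Gamma$. Let $D=D_i'$ for this term. Then
\[
e+1\le h(d_{j_0}-a_i)\le h(d_j-a_i)\le\nu(\varphi_{ij})\qquad(j\in J).
\]
Since $Df_j=\varphi_{ij}$ for $j\in J$ and $Df_j=0$ otherwise, (2) and (3) follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{delta}]
It suffices to show that, if $\delta\le1$ and \eqref{small} holds, then $\delta=1$ and some $F_j$ contains a monomial $x_ix_k$.

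Take $\Gamma$, $D$ and $e$ from Proposition \ref{field}, and put $\nu=\ord_\Gamma$. Let $x$ be any coordinate whose image in $B^0$ is nonzero, and let $\eta$ be the valuation of Lemma \ref{flow} for an integer $b$ with $e<b\le\min_j\nu(Df_j)$. It is invariant under both gradings. It agrees with $\nu$ on $B^0$, so $h^0(\eta)>0$. Since $D^2f_j=0$, we have $\eta(f_j)\ge0$. Therefore \eqref{twV} gives
\begin{equation}\label{final}
1-(b-e)-\rho NS(\eta)\ge\varepsilon h^0(\eta)\ge0.
\end{equation}
There are three cases.
\begin{itemize}
\item $e\ge1$. Take $b=e+1$. Then $S(\eta)>0$ by Lemma \ref{flow}(3), which contradicts \eqref{final}.
\item $e=0$, and $\nu(Df_j)\ge2$ for all $j$. Take $b=2$. By Lemma \ref{flow}(2), the left side of \eqref{final} is at most $-1+\rho(2/a_1-1/a_N)$. This is negative by \eqref{small}, again a contradiction.
\item $e=0$, and $\nu(Df_j)=1$ for some $j$. The image of each coordinate in $B^0$ vanishes on $\Gamma$, and $Df_j$ is the image of $\partial F_j/\partial x_i$. So this polynomial has a linear term $x_k$ with nonzero image. Then $x_ix_k$ occurs in $F_j$, and $a_k=a_i$ by hypothesis. Take $b=1$ and $x=x_k$. Lemma \ref{flow}(2) gives $S(\eta)\ge0$, so \eqref{final} forces $\varepsilon=0$, that is, $\delta=1$.
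\end{itemize}
Only the last case is possible, and it gives the required conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $I\theta<n+1$, so $\delta>1$ by Theorem \ref{delta}. A weak K\"ahler-Einstein metric exists by \cite{LXZ}, and it is an orbifold metric by \cite{LT}. It induces a Sasaki-Einstein metric on the link \cite{BGK}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{main} applies to $X$ and to $Y$. For a nontrivial valuation $\eta$ on $C$ with $h(\eta)=0$, consider
\[
A(\eta)-(1-\beta)\eta(F_0)-\big(I-(1-\beta)d_0\big)S(\eta).
\]
This is affine in $\beta$. At $\beta=1$ it is at least $I(\delta-1)S(\eta)$, where $\delta>1$. At $\beta_0=(I-d_0)/(nd_0)$ it is nonnegative, by Proposition \ref{total} for the cone over $Y$ inside $C$, with $\rho=(I-d_0)/n$ and $\varepsilon=0$. This proves stability for $\beta>\beta_0$. For $\eta=\ord_{F_0}$ the expression equals $n(\beta-\beta_0)/(n+1)$ by \eqref{sum}, which proves the converse.
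\end{proof}

\subsection{Examples}

\begin{enumerate}
\item Let $X$ be a smooth Fano complete intersection in ordinary projective space. Then $\theta=1+\sum_j(1-1/d_j)$ and $n+1=I+\sum_j(d_j-1)$. So $R(X)=1$ whenever
\[
I\le\frac{\sum_j(d_j-1)}{\sum_j(1-1/d_j)}.
\]
If the inequality is strict and all $d_j\ge3$, then $X$ is K-stable. In particular, every smooth Fano hypersurface of degree $d\ge3$ and dimension at most $2d-3$ is K\"ahler-Einstein.

\item The factor in Theorem \ref{main} cannot be improved for $c=1$. Unstable hypersurfaces of the following kind appear in \cite{CFST}. Let $k\ge4$, $d=2k+1$, $n=2k+3$, and
\[
F=x^2z+z^d+y_1^d+\dots+y_n^d,\qquad\deg x=k,\quad\deg z=\deg y_i=1.
\]
This is quasi-smooth, with $a_1=1$ and $I=k+3=\frac{n+1}2+1$. Assign the values $0$, $d$, $1$ to $x$, $z$, $y_i$. The initial form $x^2z+\sum y_i^d$ is irreducible, so we get a valuation $\eta$ with $A(\eta)=n$ and $(n+1)S(\eta)=n+2k$. Then
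\[
(n+1)\big(A(\eta)-IS(\eta)\big)=3-k<0,
\]
so this hypersurface is not K-semistable.
\end{enumerate}

\end{document}
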